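\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[english]{babel}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\eop}{\hfill$\blacksquare$\medskip}
\begin{document}
\title{The growth of eigenvalue multiplicities on closed surfaces.\\
\large{\textit{Smooth and analytic metrics.}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If the periodic geodesics of a closed surface have measure zero, the Laplace eigenvalue $\lambda^2$ has multiplicity $o(\lambda)$. We prove that this bound is optimal on every closed surface and in every conformal class: for any function $\omega\to\infty$, some smooth metric of this kind has multiplicities at least $\lambda/\omega(\lambda)$ along a sequence. For analytic metrics we prove that there is a universal rate: either all geodesics are closed, or the remainder in Weyl's law is $\OO(\lambda/\log\log\log\lambda)$.
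\end{abstract}

\section{Introduction.}
Let $(M,g)$ be a closed connected Riemannian surface with Laplacian $\Delta_g\geq0$. Let $N(\lambda)$ be the number of eigenvalues in $[0,\lambda^2]$, and set
\begin{equation}\label{def}
m_g(\lambda)=\dim\ker(\Delta_g-\lambda^2),\qquad
R_g(\lambda)=N(\lambda)-\frac{\mathrm{Area}(M)}{4\pi}\lambda^2 .
\end{equation}
Multiplicities are jumps of $R_g$, so every bound on $R_g$ is a bound on $m_g$. One always has $R_g=\OO(\lambda)$, see H\"ormander \cite{Hor}, and the multiplicities of the round sphere attain this order. Duistermaat and Guillemin \cite{DG} proved that $R_g=o(\lambda)$ when the periodic geodesics have measure zero. Rates have been obtained under further geometric or dynamical assumptions, notably by B\'erard \cite{Ber}, Volovoy \cite{Vol}, and Canzani and Galkowski \cite{CG}.

Lower bounds for $m_g$ are harder than lower bounds for $R_g$, since eigenvalues have to coincide exactly. Generic metrics have simple spectrum, by Uhlenbeck \cite{Uhl}, and flat tori have $m_g=\OO(\lambda^\varepsilon)$ for all $\varepsilon>0$. Zelditch \cite{Zel} studied metrics whose multiplicities are as large as those of the sphere. Colin de Verdi\`ere \cite{CdV1,CdV2} developed a transversality method which produces multiple eigenvalues in a finite part of the spectrum. This leaves the question of how fast $m_g$ can grow for one fixed smooth metric on an arbitrary surface. To our knowledge, no example with growth $\lambda^\varepsilon$ was known on a surface other than the sphere and the projective plane.

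We show that on every surface the bound $o(\lambda)$ cannot be improved. We also show that it can always be improved when the metric is analytic, unless all geodesics are closed.

Both proofs concern closed geodesics which are totally degenerate, in the sense that an iterate of the return map agrees with the identity to infinite order. In the smooth case we create a sequence of them. Each one carries a cluster of quasi-modes, and we collapse this cluster to a single eigenvalue by a version of Colin de Verdi\`ere's method with polynomial bounds in the frequency. In the analytic case, a large set of almost periodic geodesics forces the existence of a totally degenerate one, and then every geodesic is closed.

\section{Hypotheses and main results.}
The first result starts from a smooth metric $g_0$ on $M$ and a function $\omega$ such that:\medskip

$(H_1)$ \textit{An open subset of $(M,g_0)$ is isometric to a flat cylinder, the product of an interval and a circle.}\medskip

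$(H_2)$ \textit{The function $\omega$ is positive on $[0,\infty)$ and tends to $+\infty$ at infinity.}

\begin{remark}
\rm Every conformal class on every closed surface contains a metric satisfying $(H_1)$: in an isothermal chart, take $|z|^{-2}|dz|^2$ on an annulus. Every flat torus satisfies $(H_1)$.
\end{remark}

\begin{theorem}\label{Main1}
Under $(H_1)$ and $(H_2)$, every $C^\infty$ neighborhood of $g_0$ contains a smooth metric $g$, conformal to $g_0$, whose periodic geodesics have Liouville measure zero and which satisfies
\begin{equation*}
m_g(\lambda_p)\geq\frac{\lambda_p}{\omega(\lambda_p)}
\end{equation*}
for a sequence $\lambda_p\to\infty$.
\end{theorem}

For the second result we only assume:\medskip

$(H_3)$ \textit{The surface $(M,g)$ is real analytic and has a geodesic which is not closed.}

\begin{theorem}\label{Main2}
Under $(H_3)$ we have
\begin{equation*}
R_g(\lambda)=\OO\Big(\frac{\lambda}{\log\log\log\lambda}\Big),\qquad\lambda\to\infty,
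\end{equation*}
and consequently the same bound holds for $m_g(\lambda)$.
\end{theorem}

\begin{remark}
\rm We do not decide whether a metric of non-constant curvature can satisfy $m_g(\lambda)\geq c\lambda$ along a sequence, and we do not claim that the rate in Theorem \ref{Main2} is optimal.
\end{remark}

\section{Stable eigenvalues.}
All functions are real valued. In dimension two, $\mu$ is an eigenvalue of the metric $\rho g$ exactly when $\Delta_g-\mu\rho$ has a kernel. We write $\mathrm{Sym}(E)$ for the symmetric operators on a Euclidean space $E$. The next notion is Arnold's strong transversality hypothesis, as used in \cite{CdV2}.

\begin{definition}
Let $\mu_1,\dots,\mu_p$ be distinct positive eigenvalues of $g$, with eigenspaces $E_i$ and orthogonal projections $P_i$. They are jointly stable if the map
\begin{equation*}
\Lambda:C^\infty(M)\to\bigoplus_{i=1}^p\mathrm{Sym}(E_i),\qquad \Lambda u=(P_iuP_i)_i,
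\end{equation*}
is onto. A control space is a subspace $F\subset C^\infty(M)$ on which $\Lambda$ is bijective.
\end{definition}

We have $|\Lambda u|\leq C\|u\|_{L^1}$. Multiplying by a cut-off, we can therefore choose $F$ so that its elements vanish near any given closed curve.

\begin{lemma}\label{correction}
Let $\mu_1,\dots,\mu_p$ be jointly stable, with control space $F$. There is a smooth map $\Phi$ from a neighborhood of $0$ in $C(M)$ to $F$, with $\Phi(0)=0$, such that for small smooth $u$ the numbers $\mu_i$ are jointly stable eigenvalues of $(1+u+\Phi(u))g$, with unchanged multiplicities and with control space $F$. Moreover
\begin{equation}\label{DPhi}
\|D\Phi(0)u\|_\infty\leq C\|u\|_{L^1},
\end{equation}
and the same $C$ can be used when $g$ is replaced by one of these nearby metrics.
\end{lemma}
\pf For $\rho$ near $1$, let $\mathcal S_i(\rho)\in\mathrm{Sym}(E_i)$ be the Schur complement of $\Delta_g-\mu_i\rho$ for the splitting $E_i\oplus E_i^\perp$. It is smooth in $\rho$, and it vanishes exactly when the kernel has dimension $\dim E_i$. Since $D\mathcal S_i(1)u=-\mu_iP_iuP_i$, the implicit function theorem gives $\Phi$, with $D\Phi(0)=-(\Lambda|_F)^{-1}\Lambda$. The kernels depend continuously on $u$, which gives the other assertions. \eop

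\section{Spectrum near a totally degenerate geodesic.}
Let $\mathcal H_l$ be the space of spherical harmonics of degree $l$ on the unit sphere $\mathbb S^2$, let $\Pi_l$ be the projection onto it, and put $\mu=l(l+1)$. The eigenvalues of $\mathbb S^2$ are known to be stable \cite{CdV2}. We need this with a bound.

\begin{lemma}\label{sphere}
For $S\in\mathrm{Sym}(\mathcal H_l)$ there is a unique $V_S\in\bigoplus_{L=0}^l\mathcal H_{2L}$ with $\Pi_lV_S\Pi_l=S$. The map $S\mapsto V_S$ is linear, commutes with rotations, and satisfies $\|V_S\|_{C^k}\leq C_kl^{C+k}\|S\|$ for $l\geq1$.
\end{lemma}
\pf The kernel of $\Pi_l$ is $\frac{2l+1}{4\pi}\mathrm P_l(x\cdot y)$, where $\mathrm P_l$ is the Legendre polynomial. For $V\in\mathcal H_{2L}$ the Funk--Hecke formula gives
\begin{equation*}
\|\Pi_lV\Pi_l\|_{HS}^2=\frac{(2l+1)^2}{8\pi}\,\|V\|_{L^2}^2\int_{-1}^1\mathrm P_l^2\,\mathrm P_{2L}.
\end{equation*}
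By Adams' product formula \cite{Ad}, with $\alpha_n=4^{-n}\binom{2n}{n}\asymp(n+1)^{-1/2}$,
\begin{equation*}
\int_{-1}^1\mathrm P_l^2\,\mathrm P_{2L}=\frac{2\alpha_L^2\alpha_{l-L}}{(2l+2L+1)\alpha_{l+L}}\geq cl^{-5/2},\qquad 0\leq L\leq l.
\end{equation*}
The map $V\mapsto\Pi_lV\Pi_l$ is equivariant, so by Schur's lemma the spaces $\mathcal H_{2L}$ have orthogonal images. Hence it is injective on their sum, with a polynomial bound for its inverse. It is onto because $\sum_{L\leq l}(4L+1)=(l+1)(2l+1)=\dim\mathrm{Sym}(\mathcal H_l)$. The $C^k$ bounds follow by Sobolev embedding. \eop

Let $r$ be the latitude on $\mathbb S^2$ and fix a small $b>0$. We call a function \emph{equatorial} if its Fourier series in the longitude contains only frequencies $|j|\geq l\cos b$.

\begin{lemma}\label{local}
Let $2b\leq b_1<b_2$. If $f$ is smooth and equatorial, $\|f\|_{L^2}\leq l^C$, and $(\Delta-\mu)f=\OO(l^{-\infty})$ in $L^2(\{|r|>b_1\})$, then $f=\OO(l^{-\infty})$ in $H^1(\{|r|>b_2\})$.
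\end{lemma}
\pf Let $\theta(r)$ be a cut-off supported in $|r|>b_1$. The longitudinal derivative alone gives $\|\nabla(\theta f)\|^2\geq(l\cos b/\cos2b)^2\|\theta f\|^2$. So for large $l$,
\begin{equation*}
c\big(\|\nabla(\theta f)\|^2+l^2\|\theta f\|^2\big)\leq\|\nabla(\theta f)\|^2-\mu\|\theta f\|^2=\langle\theta^2(\Delta-\mu)f,f\rangle+\|\theta'f\|^2 .
\end{equation*}
Each use of this inequality gains a factor $l^{-1}$, and we iterate with nested cut-offs. \eop

We now assume that $(M,g)$ contains an annulus $\mathbb B$ isometric to $\{|r|<7b\}/\mathbb Z_N$, where $\mathbb Z_N$ acts by rotations about the polar axis. The $N$-th iterate of the return map of its central geodesic is the identity.

\begin{proposition}\label{new}
Let $\mu_1,\dots,\mu_p$ be jointly stable eigenvalues of $g$, with a control space $F$ whose elements vanish on $\mathbb B$. Suppose that $\|D\Phi(0)u\|_\infty\leq\frac14\|u\|_\infty$ for $u$ supported in $\mathbb B$. Then there is $c>0$ with the following property. Given $k$, for all large $l$ there are $u_l\in C_0^\infty(\mathbb B)$ and $\mu'=l(l+1)+o(1)$ such that $u_l\to0$ in $C^k$ and, for the metric $(1+u_l+\Phi(u_l))g$:

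i) $\mu'$ is an eigenvalue of multiplicity at least $cl$;

ii) the eigenvalues $\mu_1,\dots,\mu_p,\mu'$ are jointly stable.
\end{proposition}
\pf We identify functions on $\mathbb B$ with $\mathbb Z_N$-invariant functions on the band, and divide the measure of $\mathbb S^2$ by $N$. Let $\varphi(r)\in C_0^\infty(\mathbb B)$ be equal to $1$ for $|r|\leq6b$. Let $\chi\in C^\infty(M)$ vanish for $|r|\leq4b$ and be equal to $1$ outside $\{|r|<5b\}$. Both take values in $[0,1]$. Put $A=\Delta_g-\mu$. The exponents $C$ below change from line to line. They depend neither on $l$ nor on the number $K$ chosen in Step 3.\medskip

\textit{Step 1: quasi-modes.} Let $E_0\subset\mathcal H_l$ consist of the equatorial $\mathbb Z_N$-invariant harmonics, so that $\dim E_0\geq cl$. Put $E=\varphi E_0\subset C^\infty(M)$, let $P$ be the orthogonal projection onto $E$, and let $Q=1-P$. By Lemma \ref{local}, unit vectors of $E_0$ are $\OO(l^{-\infty})$ in $H^1(\{|r|>3b\})$. Thus we can identify $E_0$ with $E$ by an isometry within $\OO(l^{-\infty})$ of multiplication by $\varphi$.

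For $S\in\mathrm{Sym}(E_0)$, extended by zero to $\mathcal H_l$, the function $V_S$ is $\mathbb Z_N$-invariant. With $v_S=\varphi^2V_S$ we obtain
\begin{equation}\label{quasi}
AP=\OO(l^{-\infty}),\qquad\chi P=\OO(l^{-\infty}),\qquad Pv_SP=S+\OO(l^{-\infty})\|S\|.
\end{equation}

\textit{Step 2: a potential which moves the other modes.} Let $Z$ be the potential that Lemma \ref{sphere} associates to the projection onto $\mathcal H_l\ominus E_0$. It depends only on $r$. Put $w=\varphi^2Z$.

For a unit vector $\psi_0\in E_0$ we have $\Pi_l(Z\psi_0)=0$. Hence $Z\psi_0=(\Delta-\mu)\xi_0$, where $\xi_0\perp\mathcal H_l$ is equatorial, invariant, and of norm at most $l^C$. By Lemma \ref{local}, $\xi_0=\OO(l^{-\infty})$ in $H^1(\{|r|>4b\})$. Sending $\psi_0$ to $Q(\varphi\xi_0)$ therefore defines a linear map $\Xi:E\to E^\perp$ with
\begin{equation}\label{Xi}
wP=A\Xi+\OO(l^{-\infty}),\qquad\|\Xi\|+\|A\Xi\|\leq l^C .
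\end{equation}

Next let $\psi\in H^2(M)$ be orthogonal to $E$, and put $\epsilon=\|\chi^{1/2}\psi\|+\|A\psi\|$. Then $\|\psi-\varphi\psi\|\leq\epsilon$. Since $\chi=1$ near the support of $\nabla\varphi$, Caccioppoli's inequality gives $\|(\Delta-\mu)\varphi\psi\|\leq Cl\epsilon$. The other eigenvalues of $\mathbb S^2$ are at distance at least $2l$ from $\mu$, so $Y=\Pi_l(\varphi\psi)$ satisfies $\|\varphi\psi-Y\|\leq C\epsilon$. Also $Y\perp E_0$, so $\langle ZY,Y\rangle=\|Y\|^2$. It follows that $\langle w\psi,\psi\rangle\geq\|\psi\|^2-l^C\epsilon\|\psi\|$. Hence there is $C_0$ such that $\|w\|_\infty\leq l^{C_0}$ and
\begin{equation}\label{positive}
\langle w\psi,\psi\rangle\geq\tfrac12\|\psi\|^2-l^{C_0}\big(\langle\chi\psi,\psi\rangle+\|A\psi\|^2\big),\qquad\psi\perp E.
\end{equation}

\textit{Step 3: a spectral gap.} Put $\Gamma=8l^{C_0}$ and $\eta=l^{-K}$, with $K$ large and fixed. For $0\leq t\leq\eta$ and $\|S\|\leq\eta^{3/2}$, define
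\begin{equation*}
\mu'=\mu-t\Gamma,\qquad u=-\frac{t\big(w+\Gamma(\chi-1)\big)+v_S}{\mu'},\qquad U=-\mu'\Phi(u).
\end{equation*}
The function $u$ is supported in $\mathbb B$, and tends to $0$ in $C^k$ if $K$ is large. We have
\begin{equation*}
\Delta_g-\mu'\big(1+u+\Phi(u)\big)=A+V,\qquad V=t(w+\Gamma\chi)+v_S+U,
\end{equation*}
with $\|V\|_\infty\leq l^C\eta$. For large $l$, the map $D\Phi(u)$ has norm at most $\frac12$ on functions supported in $\mathbb B$. Therefore
\begin{equation*}
\|\partial_tU\|_\infty\leq\tfrac12(\|w\|_\infty+\Gamma)+\Gamma\|u\|_\infty\leq\tfrac34\Gamma .
\end{equation*}
As $\chi=1$ on the support of $U$, this gives $\partial_tV\geq w+\frac14\Gamma\chi$.

Let $B(t,S)=Q(A+V)Q$, acting on $E^\perp$, and let $\beta_i(t)$ be the ordered eigenvalues of $B(t,0)$. They are Lipschitz, and almost everywhere $\beta_i'=\langle\partial_tV\psi,\psi\rangle$ for a unit eigenvector $\psi$. If $|\beta_i|\leq\eta$, then $\|A\psi\|\leq l^C\eta$ by (\ref{quasi}), and (\ref{positive}) gives $\beta_i'\geq\frac14$.

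Put $\gamma=\eta l^{-3}$. Each $\beta_i$ thus lies in $[-\gamma,\gamma]$ only for $t$ in an interval of length at most $8\gamma$. By the min-max principle and Weyl's law, only $\OO(l^2)$ indices $i$ are concerned. These intervals cannot cover $[0,\eta]$, so we may fix $t$ with $\|B(t,0)^{-1}\|\leq\gamma^{-1}$. Varying $S$ changes $V$ by at most $l^C\eta^{3/2}\leq\gamma/2$. Consequently $B=B(t,S)$ satisfies $\|B^{-1}\|\leq2\gamma^{-1}$ for all $\|S\|\leq\eta^{3/2}$.\medskip

\textit{Step 4: collapse of the cluster.} Let $X=Q(A+V)P$. Since $UP=0$, the relations (\ref{quasi}) and (\ref{Xi}) give
\begin{equation*}
P(A+V)P=S+\OO(l^{-\infty}),\qquad X=tB\Xi+e,\qquad\|e\|\leq l^C\eta^{3/2}.
\end{equation*}
Expanding, we find
\begin{equation*}
X^*B^{-1}X=t^2\Xi^*B\Xi+t(\Xi^*e+e^*\Xi)+e^*B^{-1}e=\OO(l^C\eta^2).
\end{equation*}
So the Schur complement of $A+V$ is a continuous function of $S$ of the form
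\begin{equation*}
\mathcal S(S)=P(A+V)P-X^*B^{-1}X=S+\OO(l^C\eta^2).
\end{equation*}
For large $K$, the map $S\mapsto S-\mathcal S(S)$ sends the ball of radius $\eta^{3/2}$ into itself. By Brouwer's theorem $\mathcal S$ has a zero. For this $S$,
\begin{equation}\label{kernel}
\ker(A+V)=(1-B^{-1}X)E,\qquad\|B^{-1}X\|\leq l^C\eta^{1/2}.
\end{equation}
This proves i).

For ii), apply the map $\Lambda$ of the new metric to $f+v_{S'}$, with $f\in F$ and $S'\in\mathrm{Sym}(E_0)$. We obtain a $2\times2$ block matrix. The block from $f$ to the old eigenspaces has a uniformly bounded inverse. By (\ref{quasi}) and (\ref{kernel}), the block from $S'$ to the new eigenspace is $\mathrm{Id}+\OO(l^C\eta^{1/2})$, and the block from $f$ to the new eigenspace is $\OO(l^C\eta^{1/2})$. The remaining block is $\OO(l^C)$. The matrix is invertible if $K$ is large. \eop

\section{Periodic and almost periodic geodesics.}
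We identify the unit tangent bundles of all metrics with the bundle of directions $SM$, on which we fix a smooth measure $|\cdot|$ and a Riemannian distance $d$. Let $\mathrm{Per}_T(g)$ be the compact set of directions tangent to a closed geodesic of length at most $T$. Any neighborhood of this set contains $\mathrm{Per}_T(g')$ for $g'$ close to $g$. In particular, $|\mathrm{Per}_T(g)|<\varepsilon$ is an open condition on $g$.

\begin{lemma}\label{generic}
Let $g$ and $\Phi$ be as in Lemma \ref{correction}, let $\mathbb A'\subset M$ be a closed flat cylinder, and let $T,\varepsilon>0$. There are arbitrarily $C^\infty$-small functions $u$, vanishing on $\mathbb A'$, such that $|\mathrm{Per}_T((1+u+\Phi(u))g)|<\varepsilon$.
\end{lemma}
\pf Consider a periodic direction of $g$ whose linearized first return map is not the identity. The nearby periodic directions with nearby period lie in a hypersurface. By a countable covering, such directions form a null set. The directions of closed geodesics contained in $\mathbb A'$ also form a null set. Let $O$ be an open set containing both, with $|O|<\varepsilon$, and put $\mathcal K=\mathrm{Per}_T(g)\setminus O$.

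For $v\in\mathcal K$, take Fermi coordinates $(x,y)$ near a simple point of its geodesic outside $\mathbb A'$. Put $u_v=y\beta(x)\zeta(y/\delta)$, where $\beta\geq0$ is a narrow bump and $\zeta$ is a cut-off equal to $1$ near $0$. Perturbing the conformal factor in the direction $u_v$ moves the first return of $v$ with a non-zero velocity, independent of $\delta$. By (\ref{DPhi}), the correction $\Phi$ changes this velocity by $\OO(\delta^2)$, so it stays non-zero for small $\delta$. The linearized return map is the identity, so the $k$-th return moves with $k$ times this velocity.

By compactness, finitely many such functions $u_1,\dots,u_n$ serve for all $v\in\mathcal K$. Let $g_s$ be the metric associated to $u=\sum s_iu_i$. Near each point of $\{0\}\times\mathcal K$, the set $\{(s,v):v\in\mathrm{Per}_T(g_s)\}$ lies in a finite union of hypersurfaces. By Fubini's theorem, $\mathrm{Per}_T(g_s)\setminus O$ is null for almost every small $s$. \eop

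In the rest of this section we assume $(H_3)$, we write $G^t$ for the geodesic flow, and we fix $t_0>0$. The next lemma uses reversibility and the topology of $SM$, in the spirit of Gromoll and Grove \cite{GG}. For a qualitative result on equicontinuous flows, see Pries \cite{Pr}.

\begin{lemma}\label{rigid}
There is $c>0$ such that $\sup_vd(G^tv,v)\geq c\exp(-e^t)$ for all $t\geq t_0/2$.
\end{lemma}
\pf Otherwise there is a sequence of times $t\geq t_0/2$ along which $\delta=\sup_vd(G^tv,v)$ is $o(\exp(-e^t))$. A bounded subsequence would make the flow periodic, so $t\to\infty$. We have $\|G^t\|_{C^k}\leq C_ke^{C_kt}$. By interpolation, $G^t\to\mathrm{Id}$ in $C^\infty$ along the sequence.

On the universal cover, $G^tv$ is within $\OO(\delta)$ of $\kappa v$ for a deck transformation $\kappa$, which does not depend on $v$ by connectedness. Applying this to $-G^tv$ gives $\kappa^2=1$. So $G^{2t}$ is within $\OO(\delta)$ of the identity on the cover. This is impossible if the cover is not compact, since it then contains minimizing segments of every length. Passing to the cover and doubling $t$, we may assume that $M$ is a sphere.

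Let $c_0$ be a simple closed geodesic, of length $L$. It exists by the Lusternik--Schnirelmann theorem, see \cite{Gr}. Then $t=kL+\OO(\delta)$ for integers $k\to\infty$, and we may take $t=kL$. Let $f$ be the analytic first return map on a transversal at $\dot c_0(0)$. Every Taylor coefficient of $f^k-\mathrm{Id}$ at the origin tends to zero. In particular $df(0)$ is conjugate to a rotation. We claim that $df(0)=\mathrm{Id}$.

Let $W$ be the complement in $SM$ of the two orbits $\pm\dot c_0$. Choose a diffeomorphism of $M$ with the round sphere which sends $c_0$ to the equator. A point of $W$ determines an oriented great circle. It is described by the inclination $\iota\in(0,\pi)$ of this circle, the longitude $\Omega$ of its ascending node, and the angle $\vartheta$ from this node to the base point. The reversal $\sigma(v)=-v$ is
\begin{equation*}
\sigma(\iota,\Omega,\vartheta)=(\pi-\iota,\ \Omega+\pi,\ \pi-\vartheta).
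\end{equation*}
Put $\varrho=e^{-Ct}$, with $C$ large, so that $\delta=o(\varrho)$. If $v$ is at distance at least $\varrho/2$ from $\pm\dot c_0$, we close its orbit over $[0,t]$ by a short arc and obtain a loop in $W$. The set of such $v$ is connected, so the winding number of $\Omega$ along the loop does not depend on $v$. But $\sigma$ sends the loop of $v$ to the loop of $\sigma G^tv$, run backwards. This winding number is therefore equal to its opposite, and vanishes.

Now take $v$ at distance $\varrho$ from $\dot c_0$. Its loop stays near $\dot c_0$ and follows it $k$ times. There the longitude is close to $\Omega+\vartheta$, so $\vartheta$ has winding number $k$. Moreover $\vartheta$ is a polar angle in the planes transverse to $\dot c_0$. If $C$ is large, the orbit follows the linearized flow on $[0,t]$ with relative error $o(1)$. So the linearized flow makes $k+o(1)$ turns in $k$ periods. Letting $k\to\infty$, its rotation number is exactly one turn per period. Since $df(0)$ is conjugate to a rotation, the claim follows.

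If $f\neq\mathrm{Id}$, let $h$ be the first non-zero homogeneous term of $f-\mathrm{Id}$. The corresponding term of $f^k-\mathrm{Id}$ is $kh$, which does not tend to zero. Hence $f=\mathrm{Id}$. All geodesics near $c_0$ are then closed, and they have length $L$ by the first variation formula. By analyticity $G^L=\mathrm{Id}$, contrary to $(H_3)$. \eop

\begin{lemma}\label{propagation}
There is $C$ such that the following holds for large $T$ and $0<\varepsilon<1$. If the set
\begin{equation*}
\mathcal P(T,\varepsilon)=\{v:\ d(G^tv,v)\leq\varepsilon\text{ for some }t\in[t_0,T]\}
\end{equation*}
has measure at least $1/T$, then there is $\tau\in[t_0/2,T+1]$ with
\begin{equation*}
\sup_vd(G^\tau v,v)\leq C\varepsilon^{\exp(-e^{CT})}.
\end{equation*}
\end{lemma}
\pf We use a standard consequence of the two-constants theorem. Let $h$ be holomorphic with $|h|\leq1$ on the polydisc of radius $4$ in $\mathbb C^n$. If $|h|\leq\varepsilon$ on a subset of $[-1,1]^n$ of measure $a$, then
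\begin{equation}\label{two}
|h|\leq\varepsilon^{ca^n}\quad\text{on the polydisc of radius }2 .
\end{equation}
Indeed, for $n=1$ the subset has harmonic measure at least $ca$, and the general case follows one variable at a time by Fubini's theorem.

Embed $SM$ analytically in a Euclidean space. By Gronwall's lemma, for $|t|\leq T+2$ the map $G^t$ extends holomorphically, with a uniform bound, to a complex neighborhood of $SM$ of radius $e^{-CT}$. Put $\varrho=e^{-C_1T}$, with $C_1$ large. We may assume $\varepsilon\leq\varrho$, since otherwise the conclusion is trivial.

Cover $SM$ by flow boxes of size $\varrho$, and $[t_0,T]$ by intervals of length $\varrho$. For one box and one interval, the points of the box which return within $\varepsilon$ at a time in the interval have relative measure at least $e^{-CT}$. Let $f(z)$ and $\tau(z)$ be the corresponding return map and return time, on the transversal of this box. They are holomorphic and bounded on a polydisc whose radius is a large multiple of $\varrho$. We have $|f(z)-z|\leq C\varepsilon$ on a real set of relative measure at least $e^{-CT}$. By (\ref{two}), on a smaller polydisc,
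\begin{equation*}
|f(z)-z|\leq\varepsilon_1:=C\varepsilon^{\exp(-CT)} .
\end{equation*}
If $\alpha$ is the contact form restricted to the transversal, then $f^*\alpha-\alpha=d\tau$. Cauchy's estimates give $|d\tau|\leq C\varepsilon_1/\varrho$, so $|\tau(z)-\tau(0)|\leq C\varepsilon_1$. With $\tau=\tau(0)$, we obtain $|G^\tau v-v|\leq C\varepsilon_1$ on the whole box.

Every point of $SM$ is joined to this box by a chain of at most $e^{CT}$ balls of radius $\varrho$, consecutive balls overlapping in a fixed proportion. We apply (\ref{two}) to the normalized components of $G^\tau v-v$ along the chain. Each step raises the bound to a fixed positive power, and the result follows. \eop

\section{Proof of the main results.}
\textit{Proof of Theorem \ref{Main1}.} We construct metrics $g_p$, conformal to $g_0$, with three properties:\medskip

a) $g_p$ contains a flat cylinder;

b) $\lambda_1^2,\dots,\lambda_p^2$ are jointly stable eigenvalues of $g_p$, with $\lambda_i\geq i$ and with multiplicities at least $\lambda_i/\omega(\lambda_i)$;

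c) $|\mathrm{Per}_p(g_p)|<1/p$, if $p\geq1$.\medskip

\noindent For $p=0$ this is $(H_1)$, with $F=\{0\}$ and $\Phi=0$. Given $g_p$, we show that $g_{p+1}$ can be chosen arbitrarily close to $g_p$ in any $C^k$ norm.

Choose a control space $F$ whose elements vanish on a sub-cylinder. Inside it, choose two disjoint closed sub-cylinders $\mathbb A$ and $\mathbb A'$. By (\ref{DPhi}), if $\mathbb A$ is thin enough then $\|D\Phi(0)u\|_\infty\leq\frac14\|u\|_\infty$ for $u$ supported in $\mathbb A$. This remains true for the nearby metrics of Lemma \ref{correction}.

Up to a constant factor, the metric on $\mathbb A$ is $ds^2+d\theta^2$, with $\theta\in\mathbb R/2\pi\mathbb Z$ and with $s=0$ on the central circle. Let $\zeta(s)$ be a cut-off supported in $\mathbb A$ and equal to $1$ near $0$. Put
\begin{equation*}
u_N=\zeta(s)\big(\cosh^{-2}(s/N)-1\big),\qquad g'=\big(1+u_N+\Phi(u_N)\big)g_p .
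\end{equation*}
As $N\to\infty$, $g'$ tends to $g_p$ in $C^\infty$. Fix a large integer $N$. In the Mercator coordinates $(s/N,\theta/N)$, we see that a constant multiple of $g'$ contains a band $\{|r|<7b\}/\mathbb Z_N$ inside $\mathbb A$.

Proposition \ref{new} now gives metrics $g''$, arbitrarily close to $g'$ in $C^k$, with a new and arbitrarily large eigenvalue $\lambda_{p+1}^2$ of multiplicity at least $c\lambda_{p+1}$. Here $c>0$ depends only on $g'$. By $(H_2)$ we may assume that $\omega(\lambda_{p+1})\geq1/c$. The old eigenvalues keep their multiplicities, and the $p+1$ eigenvalues are jointly stable. Thus $g''$ satisfies b) at rank $p+1$, and $\mathbb A'$ is still flat.

Finally, shrink $\mathbb A'$ so that some control space for these $p+1$ eigenvalues vanishes on it, and apply Lemma \ref{generic} with $T=p+1$ and $\varepsilon=1/(p+1)$. This gives $g_{p+1}$.

We take the successive changes so small that $g_p$ converges in $C^\infty$ to a metric $g$ in the prescribed neighborhood of $g_0$, and that $g$ satisfies each of the open conditions $|\mathrm{Per}_p(g)|<1/p$. The sets $\mathrm{Per}_p(g)$ increase with $p$, so they are all null. Ordered eigenvalues depend continuously on the metric, so $m_g(\lambda_p)\geq\lambda_p/\omega(\lambda_p)$ for every $p$. \eop

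\noindent\textit{Proof of Theorem \ref{Main2}.} We use the following special case of \cite[Theorem 2]{CG}. Let $T(R)=c\log\log\log(1/R)$ for small $R$. Let $\mathcal P^R$ be the set of $v\in SM$ such that the ball of radius $R$ about $v$ meets its image under $G^t$ for some $t_0\leq|t|\leq T(R)$. Suppose that, for each $t_0>0$, the $R$-neighborhood of $\mathcal P^R$ has measure $\OO(1/T(R))$ as $R\to0$. Then $R_g(\lambda)=\OO(\lambda/T(\lambda^{-1}))$.

Since $G^t$ has Lipschitz constant at most $Ce^{C|t|}$, this neighborhood is contained in $\mathcal P(T,R^{1/2})$ for small $R$, where $T=T(R)$. If the latter set has measure at least $1/T$, Lemmas \ref{rigid} and \ref{propagation} give
\begin{equation*}
c'\exp(-e^{T+1})\leq CR^{\frac12\exp(-e^{CT})}.
\end{equation*}
For large $T$ this implies $\log(1/R)\leq\exp(e^{C'T})$, where $C'$ depends only on $g$. This is false for small $R$ if $c<1/C'$. Hence $|\mathcal P(T,R^{1/2})|<1/T$, and the bound on $R_g$ follows. The bound on $m_g$ follows because $m_g(\lambda)$ is the jump of $R_g$ at $\lambda$. \eop

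\end{document}
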